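\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}

\begin{document}

\title{Rational points and genus of curves over a fixed number field}
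\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct towers of \'etale covers of curves in which many rational points
  split completely. We use these to show that for every constant $c$ there is a
  number field over which curves of arbitrarily large genus $g$ have at least
  $cg$ rational points. We also exhibit a curve of genus $2$ over a number field
  whose rational geometric fundamental group is infinite.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a number field. For $g \geq 2$ we write $B(g,K)$ for the supremum of
$\# Y(K)$, where $Y$ runs through the curves of genus $g$ over $K$. We call
\begin{equation}\label{eq:ihara}
  A(K) = \limsup_{g \to \infty} \frac{B(g,K)}{g} \in [0,\infty] \tag{$\ast$}
\end{equation}
the \emph{Ihara constant} of $K$, since for a finite field this formula defines
the invariant introduced in \cite{Ihara}. It is essential in \eqref{eq:ihara}
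that $K$ does not vary with $g$, as any given curve acquires arbitrarily many
points over a sufficiently large field.

Caporaso, Harris and Mazur showed that Lang's conjectures imply the finiteness of
$B(g,K)$ \cite{CHM97}, and they asked how large this number can be \cite{CHM95}.
The known constructions in unbounded genus give lower bounds that are linear in
$g$, with an absolute constant. Mestre's interpolation method shows that $A(\QQ)
\geq 8$, and Brumer and Mestre found infinite families of curves with $16(g+1)$
points over a field that depends on $g$, see \cite{CHM95, Caporaso}. For finite
fields, on the other hand, Serre proved that $A(\FF_q)$ tends to infinity with
$q$ \cite{Serre}. To our knowledge it has remained open whether $A(K)$ is bounded
independently of the number field $K$. In this paper we show that it is not.

Serre's proof uses infinite towers of \'etale covers in which rational points
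split completely. Whether such towers exist over number fields was a question of
Frey, Kani and V\"olklein \cite{FKV}, see also \cite[Problem 1.9]{DiemFrey}. It
was recently answered by Keller and Pagano \cite{KellerPagano} and by Chenal
\cite{Chenal}. They apply the Golod--Shafarevich theorem to hyperelliptic curves
over $\QQ$ with rational Weierstrass points and few primes of bad reduction. This
produces one split point on a curve of very large genus. To make $A(K)$ large,
one needs a number of split points that is much larger than the genus.

\bigskip
Section \ref{sec:groups} contains the group theory that we need. Its main result
(Proposition \ref{prop:quotient}) concerns a pro-$p$ group $\pi$ together with
finitely many torsors under $\pi$, on each of which a second group acts through a
quotient with few generators. We construct an infinite quotient of $\pi$ for
which all these actions become finite. The hypothesis is a condition on each
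torsor separately, and the number of torsors is arbitrary.

As in \cite[Section 2]{Chenal}, we pass to coinvariants, but only for a subgroup
that lies deep in the Zassenhaus filtration. Adding deep relations to a
Golod--Shafarevich group is the method of cutting towers of Hajir, Maire and
Ramakrishna \cite{HMR}. That one can afford to trivialize the action of a whole
deep subgroup was used in \cite{OpenAI}, for the monodromy of a family of
punctured spheres.

In Section \ref{sec:towers} we apply this to the Galois action on paths between
rational points, and obtain a criterion for the existence of split towers
(Theorem \ref{thm:criterion}). A first consequence is Theorem \ref{thm:genus2},
which states that the curve $y^2 = x^5 - x$ has an infinite split tower over some
number field. This settles in characteristic $0$ the case of genus $2$, which is
singled out in \cite[Problem 1.9]{DiemFrey}.

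From Section \ref{sec:hyperelliptic} on we consider the curves $y^2 = (x-1)
\cdots (x-t)$, which up to a translation are those used in \cite{KellerPagano}.
Theorem \ref{thm:tower} states that for large even $t$ there is an infinite tower
over this curve in which more than $t^{2-\epsilon}$ points split over a fixed
number field. Our main result, Theorem \ref{thm:main}, follows from this. It
states that $\sup_K A(K) = \infty$, and more precisely that for every large $D$
there is a number field $K$ of degree at most $D$ with
\[
  A(K) \geq \exp \left( \tfrac{1}{17} \sqrt{\log \log D} \right).
\]
We do not decide whether $A(K)$ is infinite for a single field $K$. This question
is discussed in Section \ref{sec:question}.

\subsection*{Notations and conventions}

Curves are smooth, projective and geometrically connected, and an affine equation
stands for the smooth projective model of its function field. We write $G_F =
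\Gal(\Fbar/F)$ for the absolute Galois group of a number field $F$. A
$K$-rational point \emph{splits completely} in a cover of degree $m$ if its fiber
consists of $m$ distinct $K$-rational points. Generation of profinite groups is
always meant topologically, and $\Phi(G)$ denotes the Frattini subgroup of a
pro-$p$ group $G$.

\section{Pro-$p$ groups}\label{sec:groups}

In this section we fix a prime $p$. After recalling the Golod--Shafarevich
theorem in Section \ref{sec:zassenhaus}, we study group actions on torsors in
Section \ref{sec:torsors}. The two are combined in Section \ref{sec:quotients}.

\subsection{The Zassenhaus filtration}\label{sec:zassenhaus}

Let $G$ be a finitely generated pro-$p$ group, and let $I_G$ be the augmentation
ideal of the completed group algebra $\FF_p[[G]]$. The \emph{Zassenhaus
filtration} of $G$ is given by
\begin{equation}
  D_i(G) = \{ g \in G \mid g - 1 \in I_G^i \}, \qquad i \geq 1 .
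\end{equation}
We use the following standard facts, see \cite[Chapters 11 and 12]{DDMS} and
\cite[Section 1]{HMR}. The algebra $\FF_p[[G]]$ is the inverse limit of its
finite quotients $\FF_p[[G]]/I_G^i$. The $D_i(G)$ are open characteristic
subgroups with trivial intersection, and $D_2(G) = \Phi(G)$. The map $g \mapsto
g-1$ embeds $D_i(G)/D_{i+1}(G)$ into $I_G^i/I_G^{i+1}$, and it is an isomorphism
for $i = 1$. Finally, a surjection $G \to G'$ maps $D_i(G)$ onto $D_i(G')$.

\begin{lemma}\label{lem:generators}
  Suppose that $G$ can be generated by $r \geq 2$ elements, and let $n \geq 1$.
  \begin{enumerate}[(a)]
    \item The index of $D_n(G)$ in $G$ is at most $p^{r^n}$.
    \item There exist subsets $E_i \subset D_i(G)$ with $\# E_i \leq r^i$, for
      $i \geq n$, whose union generates $D_n(G)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Multiplication gives a surjection $(I_G/I_G^2)^{\otimes i} \to
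  I_G^i/I_G^{i+1}$. Hence $D_i(G)/D_{i+1}(G)$ is an $\FF_p$-vector space of
  dimension at most $r^i$. Statement (a) follows, because $r + \dots + r^{n-1}
  \leq r^n$. For (b), let $E_i$ be a lift of a basis of this vector space. The
  union of the $E_i$ generates $D_n(G)/D_m(G)$ for all $m > n$, and therefore it
  generates $D_n(G)$.
\end{proof}

\begin{theorem}[Golod--Shafarevich, Vinberg]\label{thm:GS}
  Let $\Fr$ be a free pro-$p$ group of rank $d$, and let $R_i \subset D_i(\Fr)$
  be a finite subset for every $i \geq 2$. Suppose that
  \begin{equation}
    1 - d \tau + \sum_{i \geq 2} \# R_i \cdot \tau^i < 0
  \end{equation}
  for some real number $0 < \tau < 1$. Then the closed normal subgroup generated
  by all the $R_i$ has infinite index in $\Fr$.
\end{theorem}

\begin{proof}
  For finitely many relations this is the theorem of \cite{Vinberg}, see also
  \cite{Ershov} and \cite[Section 1]{HMR}. The general case follows. Indeed, if
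  the normal subgroup in question were open, then it would be finitely generated,
  and hence normally generated by finitely many of the given relations.
\end{proof}

\begin{definition}
  A pro-$p$ group is \emph{of type $(d,e)$} if it is the quotient of a free
  pro-$p$ group $\Fr$ of rank $d$ by the closed normal subgroup generated by $e$
  elements of $D_2(\Fr)$.
\end{definition}

\subsection{Torsors}\label{sec:torsors}

Let $\pi$ be a finitely generated pro-$p$ group, and let $\Gamma$ be a profinite
group that acts continuously on $\pi$. For the rest of Section \ref{sec:groups}
we assume that
\begin{equation}\label{eq:trivial}
  \Gamma \text{ acts trivially on } \pi/\Phi(\pi).
\end{equation}

\begin{definition}\label{def:torsor}
  A \emph{$\Gamma$-torsor} under $\pi$ is a profinite set $\Pi$ with a
  continuous, free and transitive right action of $\pi$ and a continuous left
  action of $\Gamma$, such that $\sigma(\gamma g) = \sigma(\gamma) \sigma(g)$ for
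  all $\sigma \in \Gamma$, $\gamma \in \Pi$ and $g \in \pi$. We write
  $\Gamma(\Pi)$ for the quotient of $\Gamma$ that acts faithfully on $\Pi$.
\end{definition}

Given $\gamma, \gamma' \in \Pi$, we let $\gamma^{-1} \gamma'$ denote the unique
element $g \in \pi$ with $\gamma' = \gamma g$. The formula
\begin{equation}\label{eq:recover}
  \sigma(g) = \sigma(\gamma)^{-1} \sigma(\gamma g)
\end{equation}
shows that the action of $\Gamma$ on $\pi$ factors through $\Gamma(\Pi)$.

\begin{lemma}\label{lem:depth}
  Let $\Pi$ be a $\Gamma$-torsor under $\pi$.
  \begin{enumerate}[(a)]
    \item The group $\Gamma(\Pi)$ is a pro-$p$ group.
    \item Suppose that $\Gamma(\Pi)$ is finitely generated. Then $\gamma^{-1}
      \sigma(\gamma) \in D_i(\pi)$ for all $\sigma \in D_i(\Gamma(\Pi))$ and all
      $\gamma \in \Pi$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write $I = I_\pi$ and $M = \FF_p[[\Pi]]$. Then $M$ is a free right
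  $\FF_p[[\pi]]$-module of rank $1$, and every $\gamma \in \Pi$ is a basis. The
  submodules $M_j = M I^j$ are stable under $\Gamma$. The group $\Gamma$ acts
  trivially on $M/M_1 = \FF_p$, and by \eqref{eq:trivial} it also acts trivially
  on $I/I^2$. Multiplication gives an equivariant surjection
  \begin{equation}
    M/M_1 \otimes (I/I^2)^{\otimes j} \to M_j/M_{j+1} .
  \end{equation}
  We conclude that $\Gamma$ acts trivially on $M_j/M_{j+1}$ for all $j \geq 0$.
  In particular, it acts on each of the finite vector spaces $M/M_j$ through a
  $p$-group. Since $\Pi$ is a subset of $M = \varprojlim M/M_j$, this proves (a).

  It also follows that the augmentation ideal $J$ of $\FF_p[[\Gamma(\Pi)]]$ maps
  $M_j$ into $M_{j+1}$, so that $J^i M \subset M_i$. Let $\sigma \in
  D_i(\Gamma(\Pi))$ and put $g = \gamma^{-1} \sigma(\gamma)$. Then
  \begin{equation}
    \gamma \cdot (g-1) = (\sigma - 1) \gamma \in M_i = \gamma I^i .
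  \end{equation}
  Hence $g - 1 \in I^i$, which proves (b).
\end{proof}

\subsection{Infinite quotients}\label{sec:quotients}

We now show that the action of $\Gamma$ on finitely many torsors can be made
finite without making $\pi$ finite.

\begin{proposition}\label{prop:quotient}
  Suppose that $\pi$ is of type $(d,e)$. Let $\Pi_1, \dots, \Pi_k$ be
  $\Gamma$-torsors under $\pi$, with $k \geq 1$, such that each of the groups
  $\Gamma(\Pi_j)$ can be generated by $r \geq 2$ elements. Let $0 < \tau < 1/r$
  be a real number and $n \geq 2$ an integer such that
  \begin{equation}\label{eq:main}
    1 - d \tau + e \tau^2 + k (d+1) \frac{(r \tau)^n}{1 - r \tau} < 0 .
  \end{equation}
  Then there exist a closed normal subgroup $N$ of $\pi$ and an open normal
  subgroup $\Gamma'$ of $\Gamma$ with the following properties.
  \begin{enumerate}[(a)]
    \item The subgroup $N$ is stable under $\Gamma$ and contained in $\Phi(\pi)$.
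    \item The quotient $\Gamma/\Gamma'$ is a $p$-group of order at most
      $p^{k r^n}$.
    \item The group $\Gamma'$ acts trivially on $\pi/N$ and on every $\Pi_j/N$.
    \item The quotient $\pi/N$ is infinite.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Write $\Gamma_j = \Gamma(\Pi_j)$. We define $\Gamma'$ as the intersection of
  the inverse images of the groups $D_n(\Gamma_j)$ in $\Gamma$, and we let $N$ be
  the closed normal subgroup of $\pi$ generated by the elements
  \begin{equation}\label{eq:relations}
    \gamma^{-1} \sigma(\gamma), \qquad
    1 \leq j \leq k, \quad \gamma \in \Pi_j, \quad \sigma \in D_n(\Gamma_j).
  \end{equation}
  An element $\rho \in \Gamma$ maps the element \eqref{eq:relations} attached to
  $(\gamma, \sigma)$ to the one attached to $(\rho(\gamma), \rho \sigma
  \rho^{-1})$. Therefore $N$ is stable under $\Gamma$. By Lemma
  \ref{lem:depth}.(b) we have $N \subset D_n(\pi) \subset \Phi(\pi)$. This proves
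  (a). Statement (b) follows from Lemmas \ref{lem:depth}.(a) and
  \ref{lem:generators}.(a). By construction $\Gamma'$ acts trivially on
  $\Pi_j/N$, and then \eqref{eq:recover} shows that it acts trivially on $\pi/N$
  as well. This proves (c).

  \bigskip
  To prove (d) we replace \eqref{eq:relations} by a smaller set of relations. Let
  $g_1, \dots, g_d$ be generators of $\pi$. For every $j$ we choose an element
  $\gamma_j \in \Pi_j$, as well as subsets $E_{j,i} \subset D_i(\Gamma_j)$ for $i
  \geq n$ as in Lemma \ref{lem:generators}.(b). Let $N_0 \subset N$ be the closed
  normal subgroup generated by the elements
  \begin{equation}\label{eq:fewrelations}
    \gamma^{-1} \sigma(\gamma), \qquad
    1 \leq j \leq k, \quad
    \gamma \in \{ \gamma_j, \gamma_j g_1, \dots, \gamma_j g_d \}, \quad
    \sigma \in E_{j,i}, \quad i \geq n .
  \end{equation}

  \textbf{Claim:} We have $N_0 = N$.

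  \emph{Proof:} Let $\phi : \pi \to \pi/N_0$ be the projection, and define
  $\phi_j : \Pi_j \to \pi/N_0$ by $\phi_j(\gamma_j g) = \phi(g)$. Then
  $\phi_j(\gamma g) = \phi_j(\gamma) \phi(g)$ for all $\gamma$ and $g$. Hence
  $\gamma^{-1} \sigma(\gamma)$ lies in $N_0$ if and only if
  $\phi_j(\sigma(\gamma)) = \phi_j(\gamma)$.

  Let $\sigma \in E_{j,i}$. The relations \eqref{eq:fewrelations} give
  $\phi_j(\sigma(\gamma_j)) = 1$ and
  \begin{equation}
    \phi(\sigma(g_s)) = \phi_j(\sigma(\gamma_j)) \, \phi(\sigma(g_s))
    = \phi_j(\sigma(\gamma_j g_s)) = \phi(g_s), \qquad 1 \leq s \leq d .
  \end{equation}
  So the continuous homomorphisms $\phi \circ \sigma$ and $\phi$ are equal, and
  it follows that $\phi_j \circ \sigma = \phi_j$. The elements of $\Gamma_j$ with
  the latter property form a closed subgroup. This subgroup contains all the
  $E_{j,i}$, and therefore it contains $D_n(\Gamma_j)$. Thus all the elements
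  \eqref{eq:relations} lie in $N_0$, and the claim follows.

  For a given $i \geq n$ there are at most $k(d+1) r^i$ elements in
  \eqref{eq:fewrelations}, and they lie in $D_i(\pi)$ by Lemma
  \ref{lem:depth}.(b). Choose a presentation $\Fr \to \pi$ of type $(d,e)$ and
  lift these elements to $D_i(\Fr)$. Together with the $e$ relations of $\pi$
  they form a presentation of $\pi/N$. The corresponding series in Theorem
  \ref{thm:GS} is at most
  \begin{equation}
    1 - d \tau + e \tau^2 + k(d+1) \sum_{i \geq n} r^i \tau^i ,
  \end{equation}
  which is negative by \eqref{eq:main}. Hence $\pi/N$ is infinite.
\end{proof}

\begin{remark}\label{rem:anyk}
  Suppose that $1 - d\tau + e\tau^2 < 0$ for some $0 < \tau < 1/r$. Then
  \eqref{eq:main} holds for all sufficiently large $n$, whatever the value of
  $k$. The number of torsors only affects the index of $\Gamma'$.
\end{remark}

\section{Split towers}\label{sec:towers}

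In this section we translate Proposition \ref{prop:quotient} into a statement
about covers of curves. We fix a prime $p$ and a number field $F$.

\begin{definition}\label{def:tower}
  A \emph{$p$-tower} over a curve $Y_0/F$ is an infinite sequence
  \begin{equation}
    \cdots \to Y_2 \to Y_1 \to Y_0
  \end{equation}
  of curves over $F$ and \'etale covers of degree $p$. Let $K/F$ be a finite
  extension and let $\Sigma \subset Y_0(K)$. We say that the tower is
  \emph{split at $\Sigma$ over $K$} if for every $m$ the cover $Y_{m,K} \to
  Y_{0,K}$ is Galois and every point of $\Sigma$ splits completely in it.
\end{definition}

If such a tower exists, then the $K$-rational geometric fundamental group of
$(Y_0, P)$ in the sense of \cite{FKV} is infinite for every $P \in \Sigma$.

\subsection{The Galois action on paths}\label{sec:paths}

Let $X$ be a curve over $F$, and let $W \subset X(F)$ be a finite set, possibly
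empty. We put $U = X \setminus W$ and fix a base point $O \in U(F)$.

Consider the category of those finite \'etale covers of $U_{\Fbar}$ whose
monodromy group is a $p$-group in which the inertia groups at the points of $W$
have order dividing $p$. We let $\pi$ be the automorphism group of the fiber
functor at $O$ on this category. In other words, $\pi$ is the quotient of the
pro-$p$ completion of $\pi_1(U_{\Fbar}, O)$ by the $p$-th powers of the inertia
elements. It is a finitely generated pro-$p$ group with a continuous action of
$G_F$. For $P \in U(F)$ we let $\Pi_P$ be the set of isomorphisms from the fiber
functor at $O$ to the fiber functor at $P$. This is a right $\pi$-torsor with a
compatible action of $G_F$.

The point $O$ gives a decomposition $\pi_1(U, O) = \pi_1(U_{\Fbar}, O) \rtimes
G_F$. Let $H$ be an open normal subgroup of $\pi$ that is stable under $G_F$, and
let $\tilde{H}$ be its inverse image in $\pi_1(U_{\Fbar}, O)$. The subgroup
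$\tilde{H} \rtimes G_F$ corresponds to a cover
\begin{equation}
  X_H \to X
\end{equation}
of curves over $F$, of degree $[\pi : H]$. It is unramified outside $W$, and its
ramification indices divide $p$. The geometric fiber of $X_H$ over $P \in U(F)$
is the $G_F$-set $\Pi_P/H$. In particular, $X_H$ has an $F$-rational point over
$O$. If $K/F$ is a finite extension such that $G_K$ acts trivially on $\pi/H$,
then $X_{H,K} \to X_K$ is Galois with group $\pi/H$.

\begin{definition}
  Let $P \in U(F)$. A finite set $S$ of primes of $F$ is \emph{admissible for
  $P$} if the following holds.
  \begin{enumerate}[(a)]
    \item The set $S$ contains the primes above $p$, and $X$ has a smooth proper
      model over the ring $\OO_{F,S}$ of $S$-integers.
    \item On this model, the sections defined by the points of $W$ are pairwise
      disjoint, and they are disjoint from the sections defined by $O$ and $P$.
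  \end{enumerate}
  We write $r(F,S)$ for the minimal number of generators of the Galois group of
  the maximal pro-$p$ extension of $F$ that is unramified at all finite primes
  outside $S$.
\end{definition}

\begin{lemma}\label{lem:unramified}
  Suppose that $G_F$ acts trivially on $\pi/\Phi(\pi)$, and that $S$ is
  admissible for $P$. Then $G_F(\Pi_P)$ can be generated by $r(F,S)$ elements.
\end{lemma}

\begin{proof}
  The group $G_F(\Pi_P)$ is a pro-$p$ group by Lemma \ref{lem:depth}.(a). It
  therefore suffices to show that the action on $\Pi_P$ is unramified at every
  prime $\q \notin S$.

  Let $R \subset \Fbar$ be a strict henselization of $\OO_F$ at $\q$. The
  absolute Galois group of its fraction field is an inertia group $I_\q$. Let
  $\mathcal{U}$ be the complement of the sections defined by $W$ in the smooth
  model of $X$ over $R$. The residue characteristic of $R$ is different from $p$.
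  By Grothendieck's specialization theorem \cite[Expos\'e XIII, Section
  2]{SGA1}, base change from $\mathcal{U}$ to $U_{\Fbar}$ is an equivalence
  between the categories of finite \'etale covers whose monodromy group is a
  $p$-group. The points $O$ and $P$ extend to $R$-points of $\mathcal{U}$, and
  every finite \'etale $R$-scheme is split. Hence $I_\q$ acts trivially on the
  fibers over $O$ and $P$ of all these covers of $\mathcal{U}$, and so it acts
  trivially on $\Pi_P$.
\end{proof}

\subsection{Criteria for split towers}\label{sec:criteria}

We keep the notation of Section \ref{sec:paths}.

\begin{theorem}\label{thm:criterion}
  Let $\Sigma \subset U(F)$ be a set of $k \geq 1$ points, and let $r \geq 2$ be
  an integer. Assume that the following conditions hold.
  \begin{enumerate}[(a)]
    \item The group $\pi$ is of type $(d,e)$, and $G_F$ acts trivially on
      $\pi/\Phi(\pi)$.
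    \item For every $P \in \Sigma$ there is an admissible set $S_P$ with
      $r(F,S_P) \leq r$.
    \item The inequality \eqref{eq:main} holds for some $0 < \tau < 1/r$ and some
      $n \geq 2$.
  \end{enumerate}
  Let $H_0$ be a subgroup of $\pi$ that contains $\Phi(\pi)$. Then there exist a
  Galois $p$-extension $K/F$ of degree at most $p^{k r^n}$ and an infinite chain
  $H_0 \supset H_1 \supset \cdots$ of $G_F$-stable open normal subgroups of $\pi$
  with $[H_m : H_{m+1}] = p$, such that for every $m$ the cover $X_{H_m, K} \to
  X_K$ is Galois and all points of $\Sigma$ split completely in it.
\end{theorem}

\begin{proof}
  By Lemma \ref{lem:unramified} we may apply Proposition \ref{prop:quotient} to
  $\Gamma = G_F$ and the torsors $\Pi_P$ with $P \in \Sigma$. Let $N$ and
  $\Gamma'$ be the resulting subgroups, and let $K$ be the fixed field of
  $\Gamma'$. Then
  \begin{equation}
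    G = (\pi/N) \rtimes \Gal(K/F)
  \end{equation}
  is an infinite pro-$p$ group. We have $N \subset \Phi(\pi) \subset H_0$, so
  $H_0/N$ is an open normal subgroup of $G$ by (a).

  Every nontrivial open normal subgroup of a pro-$p$ group $G$ has a subgroup of
  index $p$ that is again open and normal in $G$, as one sees from a chief series
  of a suitable finite quotient. Since $G$ is infinite, we obtain an infinite
  chain $H_0/N \supset H_1/N \supset \cdots$ of open normal subgroups of $G$ with
  successive indices $p$. The groups $H_m$ are normal in $\pi$ and stable under
  $G_F$. By Proposition \ref{prop:quotient}.(c) the group $G_K$ acts trivially on
  $\pi/H_m$ and on $\Pi_P/H_m$ for $P \in \Sigma$. The theorem now follows from
  the description of $X_{H_m}$ in Section \ref{sec:paths}.
\end{proof}

For $W = \emptyset$ the criterion takes a simple form.

\begin{corollary}\label{cor:proper}
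  Let $X$ be a curve of genus $g \geq 2$ over $F$ with good reduction outside a
  finite set $S$ that contains the primes above $p$. Suppose that $G_F$ acts
  trivially on the $p$-torsion of the Jacobian of $X$, and that
  \begin{equation}
    r(F,S) \leq 2g - 1 .
  \end{equation}
  Then for every nonempty finite set $\Sigma \subset X(F)$ there is a $p$-tower
  over $X$ that is split at $\Sigma$ over some finite extension of $F$.
\end{corollary}

\begin{proof}
  We take $W = \emptyset$ and $O \in \Sigma$. Then $\pi$ is the pro-$p$
  completion of a surface group, which is of type $(2g,1)$, and $\pi/\Phi(\pi)$
  is the $p$-torsion of the Jacobian. The set $S$ is admissible for every point.
  Put $r = 2g-1$. At $\tau = 1/r$ the polynomial $1 - 2g\tau + \tau^2$ takes the
  negative value $-1/r + 1/r^2$, so it is also negative for a slightly smaller
  $\tau$. We conclude by Remark \ref{rem:anyk} and Theorem \ref{thm:criterion},
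  applied with $H_0 = \pi$.
\end{proof}

\begin{theorem}\label{thm:genus2}
  Let $X$ be the curve $y^2 = x^5 - x$ of genus $2$ over $\QQ(i)$. There exist a
  number field $K \supset \QQ(i)$ and a $2$-tower over $X$ that is split over $K$
  at all six Weierstrass points. In particular, the $K$-rational geometric
  fundamental group of $X$ at a Weierstrass point is infinite.
\end{theorem}

\begin{proof}
  Let $F = \QQ(i)$ and $S = \{ (1+i) \}$. The discriminant of $x^5 - x$ is
  $-2^8$, so $X$ has good reduction outside $S$. All Weierstrass points are
  $F$-rational, and hence so is the $2$-torsion of the Jacobian. The ring
  $\OO_{F,S}$ is a principal ideal domain whose unit group is generated by $i$
  and $1+i$. Kummer theory and the Burnside basis theorem give $r(F,S) = 2$, and
  Corollary \ref{cor:proper} applies.
\end{proof}

\section{Hyperelliptic curves with many split points}\label{sec:hyperelliptic}

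We now take $F = \QQ$ and $p = 2$. For an even integer $t \geq 6$ we consider the
curve
\begin{equation}\label{eq:Ct}
  C_t :\; y^2 = f_t(x) = (x-1)(x-2) \cdots (x-t)
\end{equation}
of genus $t/2 - 1$. The points that we want to split have integral $x$-coordinate,
but they are in general not rational over $\QQ$. We therefore apply Theorem
\ref{thm:criterion} to the projective line rather than to $C_t$, with
\begin{equation}\label{eq:setup}
  X = \PP^1_{\QQ}, \qquad W = \{ 1, 2, \dots, t \}, \qquad O = \infty .
\end{equation}

\subsection{Counting generators}\label{sec:counting}

We start with the fundamental group.

\begin{lemma}\label{lem:orbifold}
  In the situation of \eqref{eq:setup}, the group $\pi$ is of type $(t-1, t)$,
  and $G_{\QQ}$ acts trivially on $\pi/\Phi(\pi)$.
\end{lemma}

\begin{proof}
  By Riemann's existence theorem, $\pi$ is the pro-$2$ group with generators
  $x_1, \dots, x_{t-1}$ and relations $x_1^2, \dots, x_{t-1}^2$ and $(x_1 \cdots
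  x_{t-1})^2$. This gives the first statement. The dual of $\pi/\Phi(\pi)$ is
  spanned by the Kummer classes of the functions $(x-b)/(x-t)$ with $1 \leq b <
  t$. These functions are defined over $\QQ$, which gives the second statement.
\end{proof}

For an integer $P > t$ we let $S_P$ be the set of prime divisors of $f_t(P)$. The
bound in the next lemma is the classical estimate for the large prime factors of
a binomial coefficient.

\begin{lemma}\label{lem:primes}
  Let $P > t$ be an integer.
  \begin{enumerate}[(a)]
    \item The set $S_P$ is admissible for $P$, and $r(\QQ, S_P) = \# S_P + 1$.
    \item Let $0 < \epsilon < 1$ and suppose that $P \leq t^{2-\epsilon}$. Then
      $S_P$ contains at most $(1-\epsilon) t + t/\log t$ primes that are larger
      than $t$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have
  \begin{equation}\label{eq:binomial}
    f_t(P) = t! \binom{P-1}{t} .
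  \end{equation}
  In particular, $S_P$ contains all primes up to $t$. So modulo a prime outside
  $S_P$ the points of $W$ are pairwise distinct, and they are distinct from $P$
  and $\infty$. Therefore $S_P$ is admissible. The maximal elementary abelian
  $2$-extension of $\QQ$ that is unramified at the finite primes outside $S_P$ is
  generated by the square roots of $-1$ and of the primes in $S_P$. Now (a)
  follows from the Burnside basis theorem.

  Let $m$ be the number of primes in $S_P$ that are larger than $t$. By
  \eqref{eq:binomial} their product divides the binomial coefficient. Using $t!
  \geq t^t \exp(-t)$ we find
  \begin{equation}
    t^m \leq \binom{P-1}{t} \leq \frac{P^t}{t!} \leq t^{(1-\epsilon)t} \exp(t) .
  \end{equation}
  Taking logarithms gives (b).
\end{proof}

\subsection{Construction of the tower}\label{sec:construction}

We can now split a number of points that is almost quadratic in the genus of
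$C_t$.

\begin{theorem}\label{thm:tower}
  Let $0 < \epsilon < 1$, and let $t$ be an even integer that is sufficiently
  large in terms of $\epsilon$. Then there exist a Galois $2$-extension $K/\QQ$
  and a $2$-tower $\cdots \to Y_1 \to Y_0 = C_t$ over $\QQ$ with the following
  properties.
  \begin{enumerate}[(a)]
    \item All points of $C_t$ whose $x$-coordinate is an integer $P$ with $t < P
      \leq t^{2-\epsilon}$ are $K$-rational, and the tower is split at these
      points over $K$.
    \item We have $[K : \QQ] \leq \exp \exp \left( 17 \epsilon^{-2} (\log t)^2
      \right)$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Let $\Sigma$ be the set of integers $P$ with $t < P \leq t^{2-\epsilon}$. We
  verify the conditions of Theorem \ref{thm:criterion} with
  \begin{equation}
    r = \left\lfloor \left( 1 - \frac{\epsilon}{2} \right) t \right\rfloor,
    \qquad
    \tau = \left( 1 + \frac{\epsilon}{2} \right) \frac{1}{t},
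    \qquad
    n = \left\lceil 16 \epsilon^{-2} \log t \right\rceil .
  \end{equation}
  Condition (a) holds with $(d,e) = (t-1,t)$, by Lemma \ref{lem:orbifold}. The
  number of primes up to $t$ is $o(t)$. Therefore Lemma \ref{lem:primes} shows
  that
  \begin{equation}
    r(\QQ, S_P) \leq (1 - \epsilon) t + o(t) \leq r
  \end{equation}
  for all $P \in \Sigma$, provided that $t$ is large. This is condition (b).

  For condition (c) we note that $r \tau \leq 1 - \epsilon^2/4 \leq
  \exp(-\epsilon^2/4)$, so that $(r\tau)^n \leq t^{-4}$. Moreover, we have $k =
  \# \Sigma \leq t^2$ and $d + 1 = t$. The left-hand side of \eqref{eq:main} is
  therefore at most
  \begin{equation}
    1 - \left( 1 - \frac{1}{t} \right) \left( 1 + \frac{\epsilon}{2} \right)
      + \frac{1}{t} \left( 1 + \frac{\epsilon}{2} \right)^2
      + \frac{4}{\epsilon^2 t} .
  \end{equation}
  This tends to $-\epsilon/2$ as $t \to \infty$, so (c) holds for large $t$.

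  Since $t$ is even, there is a character $\pi \to \ZZ/2\ZZ$ that is nontrivial
  on the inertia groups at all points of $W$. Let $H_0$ be its kernel. Then
  $X_{H_0}$ is the quadratic twist of $C_t$ that has a rational point over
  $\infty$. As $f_t$ is monic, this is $C_t$ itself. Let $K$ and $H_m$ be as in
  Theorem \ref{thm:criterion}, and put $Y_m = X_{H_m}$. The ramification indices
  of $Y_m \to \PP^1$ over $W$ divide $2$, and those of $C_t \to \PP^1$ are equal
  to $2$. Hence $Y_m \to C_t$ is \'etale, and the $Y_m$ form a $2$-tower over
  $C_t$. The cover $Y_{m,K} \to \PP^1_K$ is Galois and the points of $\Sigma$
  split completely in it. This proves (a).

  Finally, we have $\log_2 [K : \QQ] \leq k r^n \leq t^{n+2}$, and $n + 2 \leq 17
  \epsilon^{-2} \log t$ for large $t$. This proves (b).
\end{proof}

\begin{remark}
  It matters here that Theorem \ref{thm:criterion} allows a different set $S_P$
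  for every point. The union of the sets $S_P$ contains all primes up to
  $t^{2-\epsilon} - 1$, and their number is far larger than the number of
  generators of $\pi$.
\end{remark}

\section{Comparing the number of points and the genus}\label{sec:comparison}

In this section we deduce our lower bound for the Ihara constant
\eqref{eq:ihara}, and we indicate what our method leaves open.

\subsection{A lower bound for the Ihara constant}\label{sec:lowerbound}

In an \'etale tower the genus and the number of points above the split points
both grow linearly with the degree. This gives our main result.

\begin{theorem}\label{thm:main}
  \begin{enumerate}[(a)]
    \item For every real number $c$ there exist a number field $K$ and curves
      $Y_m$ over $\QQ$ with $g(Y_m) \to \infty$ such that
      \begin{equation}
        \# Y_m(K) \geq c \cdot g(Y_m) \qquad \text{for all } m .
      \end{equation}
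    \item For every sufficiently large $D$ there exists a Galois $2$-extension
      $K/\QQ$ of degree at most $D$ such that
      \begin{equation}
        A(K) \geq \exp \left( \tfrac{1}{17} \sqrt{\log \log D} \right).
      \end{equation}
  \end{enumerate}
\end{theorem}

\begin{proof}
  We apply Theorem \ref{thm:tower} with $\epsilon = 1/2$ and a large even integer
  $t$. The number of integers $P$ with $t < P \leq t^{3/2}$ is at least
  $t^{3/2}/2$. Each of them has two inverse images in $C_t(K)$, and these split
  completely in $Y_m$. The Riemann--Hurwitz formula gives
  \begin{equation}
    g(Y_m) = 2^m (t/2 - 2) + 1 \leq 2^m t .
  \end{equation}
  We conclude that $g(Y_m) \to \infty$ and that
  \begin{equation}\label{eq:ratio}
    \# Y_m(K) \geq 2^m t^{3/2} \geq t^{1/2} g(Y_m) \qquad \text{for all } m .
  \end{equation}
  Taking $t \geq c^2$ proves (a).

  For (b), write $L = \log \log D$, and let $t$ be the largest even integer with
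  $68 (\log t)^2 \leq L$. Then $[K : \QQ] \leq D$ by Theorem
  \ref{thm:tower}.(b). We have $t \geq \exp(\sqrt{L/68}) - 2$ and $2\sqrt{68} <
  17$. For large $D$ it therefore follows from \eqref{eq:ratio} that $A(K) \geq
  t^{1/2} \geq \exp(\sqrt{L}/17)$.
\end{proof}

\begin{corollary}
  There is no constant $c$ such that $B(g,K) \leq (c + o(1)) g$ as $g \to \infty$
  for every number field $K$, even if the error term is allowed to depend on $K$.
\end{corollary}

\begin{proof}
  Such a bound would imply $A(K) \leq c$ for all $K$, in contradiction with
  Theorem \ref{thm:main}.
\end{proof}

\subsection{An upper bound for the Ihara constant?}\label{sec:question}

Over a finite field the Ihara constant is finite, by the Weil bound. It is
natural to ask whether also
\begin{equation}\label{eq:question}
  A(K) < \infty
\end{equation}
for every number field $K$. This would be a strong form of the uniformity
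conjecture in large genus, and Theorem \ref{thm:main} shows that any such bound
has to depend on $K$.

Our construction does not disprove \eqref{eq:question}. The subgroup $N$ in
Proposition \ref{prop:quotient} is contained in $\Phi(\pi)$, so the field $K$ in
Theorem \ref{thm:tower} contains the square roots of $(P-b)/(P-t)$ for all $P \in
\Sigma$ and $1 \leq b < t$. It therefore grows with $t$. Moreover, each of our
towers contains at most one curve of any given genus. So our results give no
information on the largest number of points that is attained by infinitely many
curves of the same genus. By \cite{CHM97}, the strong form of Lang's conjecture
predicts that this number is bounded independently of $K$, and Theorem
\ref{thm:main} is compatible with this prediction.

\end{document}
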